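\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[english]{babel}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{{\rm i}}
\newcommand{\sE}{\mathsf E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{{\bf Normal form coordinates and the Killip--Simon theorem for Schr\"odinger operators with finite gap essential spectrum}}
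\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.}
For an arbitrary finite gap set, we construct global coordinates on the class of half line Schr\"odinger potentials whose distance to the isospectral torus is square summable. They consist of a point of the torus and a normal component in $L^2$. In these coordinates a nonnegative spectral functional equals one eighth of the squared norm of the normal component, with no remainder. As a consequence we obtain necessary and sufficient spectral conditions for a potential to belong to this class. This extends the theorem of Killip and Simon on $L^2$ potentials from $[0,\infty)$ to all finite gap sets.

\medskip
\noindent
{\em Keywords:} Schr\"odinger operators, finite gap potentials, sum rules, normal form.

\medskip
\noindent
{\em MSC 2020:} 34L40, 34A55, 37K10

\tableofcontents

\section{Introduction}\label{sec1}

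The aim of this paper is to characterize by their spectral data the potentials which approach a torus of finite gap potentials at a square summable rate. We study the operator
\[
H_V=-\partial_x^2+V \quad \text{on } L^2(\R_+), \qquad V\in L^2_{loc}([0,\infty),\R),
\]
with the Dirichlet condition at $0$. In the limit point case we denote by $m(z)=\psi'(0)/\psi(0)$ its Weyl function, where $\psi$ is the square integrable solution of $-\psi''+V\psi=z\psi$, and by $\rho$ its spectral measure. Throughout the paper we fix $g\ge0$, real numbers $\lambda_0<\dots<\lambda_{2g}$, and the set
\[
\sE:=[\lambda_0,\infty)\setminus\bigcup_{j=1}^g(\lambda_{2j-1},\lambda_{2j}).
\]

We begin by recalling the finite gap potentials with spectrum $\sE$. Let $R(z):=\prod_{i=0}^{2g}(z-\lambda_i)$ and let $\Gamma$ be the compact Riemann surface of the curve $y^2=-R(z)$. It has one point $\infty$ at infinity, and the points over the $j$th closed gap form a circle $O_j$. Denote by $y(z)$ the branch on $\C\setminus\sE$ with $y(z)\sim-z^g\sqrt{-z}$ as $z\to-\infty$, and set $z^\pm:=(z,\pm y(z))\in\Gamma$.

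Let $\cT:=O_1\times\dots\times O_g$. To $\theta=((\mu_j,y_j))_{1\le j\le g}\in\cT$ we associate $F(z):=\prod_j(z-\mu_j)$, the polynomial $G$ of degree less than $g$ with $G(\mu_j)=y_j$, and
\begin{equation}\label{defM}
U(\theta):=\sum_{i=0}^{2g}\lambda_i-2\sum_{j=1}^g\mu_j,\qquad
M(\theta,p):=\frac{y+G(z)}{F(z)},\quad p=(z,y)\in\Gamma .
\end{equation}
The Dubrovin vector field $X$ on $\cT$ is given by
\[
X\mu_j=-2y_j/F'(\mu_j),\qquad Xy_j=R'(\mu_j)/F'(\mu_j).
\]
We write $\theta\cdot x$ for its flow and put $U_\theta(x):=U(\theta\cdot x)$. For $g=0$, $\cT$ is a point and $U_\theta\equiv\lambda_0$.

\begin{theorem}[\cite{Du}, \cite{GH}, \cite{Le}]\label{thmFG}
For any $\theta\in\cT$ the following holds.
\begin{description}
\item[{\rm (F1)}] The Riccati equation $XM=U-z-M^2$ is satisfied.
\item[{\rm (F2)}] The operator $-\partial_x^2+U_\theta$ on $L^2(\R)$ has spectrum $\sE$. For $z\notin\sE$, the solution with $\psi'(0)/\psi(0)=M(\theta,z^\pm)$ is square integrable near $\pm\infty$. In particular $M_\pm(\theta,z):=\pm M(\theta,z^\pm)$ are Herglotz functions of $z$.
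\end{description}
\end{theorem}

The set $\{U_\theta\}$ is called the isospectral torus of $\sE$. We measure the distance of $V$ to it by
\begin{equation}\label{defD}
D(V):=\sum_{n\ge0}\ \min_{\theta\in\cT}\int_0^2|V(n+x)-U_\theta(x)|^2dx,\qquad \cC:=\{V: D(V)<\infty\}.
\end{equation}
For $\sE=[0,\infty)$ one has $\cC=L^2(\R_+)$.

Killip and Simon characterized the spectral measures of Hilbert--Schmidt perturbations of the free Jacobi matrix in \cite{KS1}. In \cite{KS2} they did the same for Schr\"odinger operators with $L^2$ potentials, following work of Deift and Killip \cite{DK}. When the spectrum has gaps, the free operator has to be replaced by the whole isospectral torus. For Jacobi matrices, the corresponding theorem was proved by Damanik, Killip and Simon \cite{DKS} in the periodic case with all gaps open, and by Yuditskii \cite{Y} for every finite gap set. Both proofs apply a polynomial or rational function to a suitable matrix, so as to reduce the problem to a perturbation of a block shift.

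For Schr\"odinger operators with gaps, we know only of results in one direction. Killip \cite{Ki} showed that $L^2$ perturbations of a periodic potential preserve the absolutely continuous spectrum. Remling \cite{Re} showed that a uniformly locally integrable potential converges weakly to the torus, without a rate, if $\sE$ is both the essential spectrum and an essential support of the absolutely continuous spectrum. To our knowledge, no spectral characterization of $\cC$ is available for any $g\ge1$. What is missing is a sum rule with a nonnegative spectral side whose other side measures the distance to the torus. We obtain one, and express it in coordinates that resemble the normal form coordinates near finite gap tori which Kappeler and Montalto \cite{KM} developed for the defocusing NLS equation.

The statement of the main result requires some more notation. Choose one point $c_j\in(\lambda_{2j-1},\lambda_{2j})$ in each gap and define
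\[
W(z):=\frac{y(z)}{\prod_j(z-c_j)},\qquad \omega(\lambda):=\frac{|R(\lambda)|^{1/2}}{\prod_j|\lambda-c_j|},\quad \lambda\in\sE .
\]
For any $\theta$ with $\mu_j=c_j$ for all $j$, one has $W=(M_++M_-)/2$. So $W$ is a Herglotz function, and $W(\lambda+\ii0)=\ii\omega(\lambda)$ on $\sE$. Each component of $\R\setminus(\sE\cup\{c_1,\dots,c_g\})$ has exactly one endpoint $\lambda_i$ in $\sE$. On this component we set
\[
P(\lambda):=\int_{\lambda_i}^\lambda W(t)\,dt .
\]
Since $W$ is increasing there and vanishes at $\lambda_i$, the function $P$ is positive. Near $\lambda_i$ it is comparable to $|\lambda-\lambda_i|^{3/2}$. For $\im m\ge0$ and $\im n>0$ let
\[
\tau(m,n):=\frac{|m-\overline n|^2}{4\,\im m\,\im n}\in[1,\infty].
\]

We call $V$ {\em admissible} if $H_V$ is in the limit point case, is bounded below, and $\sigma_{ess}(H_V)\subseteq\sE$. Then the Weyl function $m_x$ of $V(x+\cdot)$ is meromorphic on $\C\setminus\sE$. By Lemma \ref{lemI} below there is exactly one point $\theta_V(x)\in\cT$ with
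\begin{equation}\label{phase}
M_+(\theta_V(x),c_j)=m_x(c_j)\in\R\cup\{\infty\},\qquad 1\le j\le g .
\end{equation}
We refer to the path $\theta_V$ as the {\em phase} of $V$.

Let $H_V^\sharp$ be the operator on $L^2(\R)$ whose potential is $U_{\theta_V(0)}$ on $\R_-$ and $V$ on $\R_+$, and let $\nu_n$ be its eigenvalues in $\R\setminus\sE$. By \eqref{phase} and (F2), none of them equals one of the $c_j$. Define
\begin{equation}\label{defZ}
Z(V):=\frac1{2\pi}\int_\sE\log\tau\big(m(\lambda+\ii0),M_+(\theta_V(0),\lambda+\ii0)\big)\,\omega(\lambda)\,d\lambda+\sum_nP(\nu_n)\ \in[0,\infty].
\end{equation}
Our main result reads as follows.

\begin{theorem}\label{main}
There is a real analytic vector field $Y$ on $\cT$ such that the map $\Psi$, defined on $\cT\times L^2(\R_+)$ by
\begin{equation}\label{defPsi}
\Psi(\theta_0,v):=U(\theta)+v,\qquad \theta'=X(\theta)+v\,Y(\theta),\quad \theta(0)=\theta_0,
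\end{equation}
has the following properties.
\begin{description}
\item[{\rm (N1)}] $\Psi$ is a bijection onto $\cC$, and $\Psi(\theta_0,0)=U_{\theta_0}$.
\item[{\rm (N2)}] Every $V=\Psi(\theta_0,v)$ is admissible, and the path $\theta$ in \eqref{defPsi} is its phase.
\item[{\rm (N3)}] The functional $Z$ is in normal form: $Z(\Psi(\theta_0,v))=\frac18\|v\|^2$. More generally, for every admissible $V$,
\begin{equation}\label{sumrule}
Z(V)=\frac18\int_0^\infty\big|V(x)-U(\theta_V(x))\big|^2dx,
\end{equation}
where both sides may be infinite.
\item[{\rm (N4)}] For $V=\Psi(\theta_0,v)$ one has $D(V)\lesssim\|v\|^2$. There is $\delta>0$ such that $\|v\|^2\lesssim D(V)$ whenever $D(V)\le\delta$.
\end{description}
\end{theorem}

\begin{remark}
For $\sE=[0,\infty)$, \eqref{sumrule} is the sum rule of \cite{KS2}, a half line version of the Zakharov--Faddeev trace formula for the KdV integral $\int V^2$. For $g\ge1$ no arithmetic condition on $\sE$ is needed, so $U_\theta$ may be periodic or quasi-periodic. The base point is allowed to drift along the torus: for instance, $U_\theta(x+\log(1+x))$ belongs to $\cC$. Sets with infinitely many gaps, such as the spectrum of a generic periodic potential, are not covered.
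\end{remark}

\noindent
{\em Outline of the construction of $\Psi$:}
In \cite{KM}, which builds on Kuksin \cite{K}, a point near a finite gap torus is first written as a base point plus a term linear in the normal variables. This map is then composed with a corrector, given by the flow of a smoothing vector field. After the correction, the Hamiltonian is in normal form up to order three.

Similarly, we write $\Psi=\Psi_L\circ\Psi_C$. The map
\[
\Psi_L(\vartheta,w):=U(\vartheta)+w
\]
is affine in the normal component $w$. Since the half line is not compact, the base point $\vartheta$ has to be a path, with $\vartheta'-X(\vartheta)\in L^2$. Modulated base points of this kind also appear in the stability theory of cnoidal waves \cite{BdR}.

The corrector $\Psi_C$ selects the path by means of the flow in \eqref{defPsi}. In \cite{KM} the corrector is dictated by the symplectic form and is found by Moser's argument. Here it is dictated by the poles $c_j$ of $W$. Each pole would contribute to the sum rule a nonlocal term without a sign, and the interpolation condition \eqref{phase} removes all of these terms. The remaining contribution comes from $z=\infty$ and is exactly $v^2/8$.

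Several ingredients are taken from earlier work. The transmission coefficient $1/\tau$ of a glued operator, and the combination of a step-by-step identity with lower semicontinuity, come from \cite{KS1}, \cite{KS2}. Marked points in the gaps, serving as poles, are used in \cite{Y}.

Theorem \ref{main} leads to the following spectral characterization.

\begin{theorem}\label{thmKS}
A real potential $V\in L^2_{loc}[0,\infty)$ belongs to $\cC$ if and only if $H_V$ is in the limit point case and the following three conditions hold.
\begin{description}
\item[{\rm (S1)}] $\sigma_{ess}(H_V)=\sE$.
\item[{\rm (S2)}] The eigenvalues $E_n$ of $H_V$ outside $\sE$ satisfy $\sum_n\dist(E_n,\sE)^{3/2}<\infty$.
\item[{\rm (S3)}] $\displaystyle\int_\sE\log\Big(\frac{|m(\lambda+\ii0)+\ii\omega(\lambda)|^2}{4\,\omega(\lambda)\,\im m(\lambda+\ii0)}\Big)\,\omega(\lambda)\,d\lambda<\infty$.
\end{description}
\end{theorem}

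In particular, for $V\in\cC$ the set $\sE$ is an essential support of the absolutely continuous spectrum. One can also dispense with the Weyl function, and with the assumption that a potential is given. Let $\rho_0$ be the spectral measure of $V=0$, and fix $\lambda_*>\max(\lambda_{2g},0)$.

\begin{corollary}\label{corKS}
A positive Radon measure $\rho$ on $\R$ is the spectral measure of a potential in $\cC$ if and only if
\begin{description}
\item[{\rm (a)}] $\supp\rho=\sE\cup\{E_n\}$ with $\sum_n\dist(E_n,\sE)^{3/2}<\infty$;
\item[{\rm (b)}] the density $\rho'$ of its absolutely continuous part satisfies $\int_{\sE\cap(-\infty,\lambda_*+1]}\omega\log\rho'\,d\lambda>-\infty$;
\item[{\rm (c)}] the measure $\widetilde\rho$, equal to $\rho_0$ on $(-\infty,\lambda_*)$ and to $\rho$ on $[\lambda_*,\infty)$, is the spectral measure of a potential in $L^2(\R_+)$.
\end{description}
\end{corollary}

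Condition (c) concerns only high energies, and the main theorem of \cite{KS2} expresses it explicitly in terms of $\rho$.

\medskip
\noindent
{\em Organization:}
Section \ref{sec2} contains the spectral setup. Sections \ref{sec3} and \ref{sec4} treat $\Psi_L$ and $\Psi_C$. Theorem \ref{main} is proved in Section \ref{sec5}, and Theorem \ref{thmKS} and Corollary \ref{corKS} in Section \ref{sec6}. The appendices provide a version of the residue theorem and a high energy limit.

\medskip
\noindent
{\em Notation:}
We write $\|\cdot\|$ for the norm of $L^2(\R_+)$ and fix a Riemannian metric on $\cT$. Primes on functions of $x$ denote $\partial_x$. At points of $\sE$, functions of $z$ are evaluated as limits from the upper half plane. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $\sE$ and the $c_j$, unless indicated otherwise.

\section{Spectral setup}\label{sec2}

We write the eigenvalue equation as a system for $\xi=(\psi,\psi')^t$,
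\[
\xi'=A_V\xi,\qquad A_V:=\begin{pmatrix}0&1\\ V-z&0\end{pmatrix}=A_U+(V-U)N,\qquad N:=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\]
Let $[\xi,\eta]:=\xi_1\eta_2-\xi_2\eta_1$. Since $A_V$ is traceless, $[A_V\xi,\eta]+[\xi,A_V\eta]=0$. A point $M\in\C\cup\{\infty\}$ is identified with the line through $(1,M)^t$. The chordal distance of two lines is $|[\xi,\eta]|/(|\xi||\eta|)$.

For admissible $V$ and $z\notin\sE$, we denote by $\xi(x,z)$ the Weyl solution. It spans the line $m_x(z)$. Locally it can be chosen holomorphic in $z$ and real for real $z$. We use the classical asymptotics (see \cite{At})
\begin{equation}\label{atk}
m_x(\ii\Lambda)=-\sqrt{-\ii\Lambda}+o(1),\qquad \Lambda\to+\infty,
\end{equation}
which holds locally uniformly in $x$.

\begin{lemma}\label{leme}
$(i)$ The line $M(\theta,p)$ is real analytic in $\theta\in\cT$ and holomorphic in $p\in\Gamma\setminus\{\infty\}$. If $e=e(\theta,p)$ is a local nonvanishing section of it, then
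\begin{equation}\label{transport}
Xe-A_{U}e\in\C e .
\end{equation}
The vectors $e_\pm:=e(\theta,z^\pm)$ are linearly independent unless $z$ is one of the $\lambda_i$.

\noindent
$(ii)$ For $(\theta,z)$ near any point $(\theta_0,\lambda_i)$, the section can be chosen so that $|e_\pm|\ge1$, the vectors $e_\pm$ and their $\theta$-derivatives are bounded, and
\[
|e_+-e_-|=|[e_-,e_+]|\asymp|z-\lambda_i|^{1/2}.
\]

\noindent
$(iii)$ As $|z|\to\infty$, $M_\pm(\theta,z)+\sqrt{-z}$ and its $\theta$-derivatives are $O(|z|^{-1/2})$. In the interior of $\sE$ one has $M_-=-\overline{M_+}$ and $\im M_\pm>0$.
\end{lemma}

\begin{proof}
The function $J:=(-R-G^2)/F$ is a polynomial in $z$. The line $M(\theta,p)$ is the eigenspace of
\[
\begin{pmatrix}-G&F\\ J&G\end{pmatrix}
\]
for the eigenvalue $y$. The determinant of this matrix is $R$, which has simple zeros, so the matrix never vanishes. Its eigenspaces are therefore one dimensional, also at the branch points, and they depend analytically on $(\theta,p)$. Formula \eqref{transport} restates (F1). This proves $(i)$.

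At $z=\lambda_i$ one has $FJ=-G^2$, so $F$ or $J$ is nonzero there. Accordingly take $e=(1,(y+G)/F)^t$ or $e=((y-G)/J,1)^t$. Then $[e_-,e_+]$ equals $2y/F$ or $-2y/J$, and $(ii)$ follows. Item $(iii)$ is read off from \eqref{defM}, since $y$ is purely imaginary on $\sE$.
\end{proof}

For real $c\notin\sE$, choose $e_\pm=e(\theta,c^\pm)$ real and of length one, and set $s_\pm(\theta):=(A_Ue_\pm)\cdot e_\pm$. This does not depend on the signs of $e_\pm$. Along the flow of $X$, it is the logarithmic derivative of the norm of the solution spanning $e_\pm$.

\begin{lemma}\label{lemhyp}
For any real $c\notin\sE$ there is $\ell>0$ such that $\mp\int_0^\ell s_\pm(\theta\cdot x)\,dx\ge2$ for all $\theta\in\cT$.
\end{lemma}

\begin{proof}
By (F2) and the boundedness of $U$, the solution spanning $e_+$ tends to $0$ as $x\to+\infty$. So for each $\theta$ there is $x_\theta>0$ with $\int_0^{x_\theta}s_+(\theta'\cdot x)dx<-1$ for all $\theta'$ near $\theta$. Cover $\cT$ by finitely many such neighbourhoods and concatenate the time intervals. This gives
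\[
\int_0^\ell s_+(\theta\cdot x)dx\le C-\ell/C
\]
for all $\theta$ and $\ell$. The argument for $s_-$ is the same, with $x$ reversed.
\end{proof}

\section{The map $\Psi_L$}\label{sec3}

Let $\cX$ be the set of pairs $(\vartheta,w)$, where $\vartheta:[0,\infty)\to\cT$ is locally absolutely continuous and $w$ is a real function, such that
\[
f:=|\vartheta'-X(\vartheta)|+|w|\in L^2(\R_+).
\]
We call $f$ the {\em defect} of the pair. By Gronwall's inequality,
\begin{equation}\label{gron}
\dist\big(\vartheta(x+t),\vartheta(x)\cdot t\big)\lesssim_\ell\int_x^{x+\ell}f,\qquad 0\le t\le\ell .
\end{equation}
In this section we study $\Psi_L(\vartheta,w)=U(\vartheta)+w$ on $\cX$.

\begin{lemma}\label{lememb}
For all $\theta,\theta'\in\cT$ one has $\dist(\theta,\theta')\lesssim\|U_\theta-U_{\theta'}\|_{L^2(0,1)}$.
\end{lemma}

\begin{proof}
By compactness, it suffices to show that the smooth map $\theta\mapsto U_\theta\in L^2(0,1)$ is an injective immersion. By (F1), the Laurent coefficients of $M(\theta,\cdot)$ at $\infty$ are universal polynomials in the derivatives of $U_\theta$ at $0$. Hence $U_\theta|_{(0,1)}$ determines $M(\theta,\cdot)$, and so it determines the finite poles $(\mu_j,y_j)$ of this function.

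Likewise, a tangent vector $\widehat\theta$ which annihilates $U_\theta|_{(0,1)}$ annihilates $M(\theta,\cdot)$. But if $\widehat\theta\neq0$, it moves one of the simple poles, and $\widehat\theta M$ has a double pole there.
\end{proof}

\begin{proposition}\label{propL}
One has $\Psi_L(\cX)=\cC$. More precisely, $D(\Psi_L(\vartheta,w))\lesssim\|f\|^2$, and every $V\in\cC$ has a preimage with $\|f\|^2\lesssim D(V)$.
\end{proposition}

\begin{proof}
The first estimate follows from \eqref{gron} by taking $\theta=\vartheta(n)$ in the $n$th term of \eqref{defD}.

Conversely, let $\theta_n$ realize the minimum $d_n^2$ in the $n$th term. Comparing two consecutive terms on $(n+1,n+2)$, we get from Lemma \ref{lememb}
\[
\dist(\theta_n\cdot1,\theta_{n+1})\lesssim d_n+d_{n+1}.
\]
Let $\sigma_n:[0,1]\to\cT$ be a shortest geodesic from $\theta_n$ to $\theta_{n+1}\cdot(-1)$, and put $\vartheta(n+t):=\sigma_n(t)\cdot t$ for $0\le t\le1$. This path is continuous. On $[n,n+1]$, both $|\vartheta'-X(\vartheta)|$ and $|U(\vartheta)-U_{\theta_n}(\cdot-n)|$ are $O(d_n+d_{n+1})$. It remains to set $w:=V-U(\vartheta)$.
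\end{proof}

Next we compare the Weyl solutions of $\Psi_L(\vartheta,w)$ with the Floquet solutions at the base point.

\begin{proposition}\label{propdich}
Let $(\vartheta,w)\in\cX$ and $V=\Psi_L(\vartheta,w)$. Then $V$ is admissible. Moreover, for any real $c\notin\sE$ the following holds.

\noindent
$(i)$ The chordal distance between $m_x(c)$ and $M_+(\vartheta(x),c)$ belongs to $L^2(\R_+)$. Its norm is $\lesssim_c\|f\|$ if $\|f\|$ is sufficiently small, depending on $c$.

\noindent
$(ii)$ A solution of $\xi'=A_V\xi$ at $z=c$ which lies in the line $M_+(\vartheta(x),c)$ for all $x$ is square integrable.
\end{proposition}

\begin{proof}
Since $V$ is the sum of a bounded function and an $L^2$ function, $H_V$ is in the limit point case and bounded below. The constants below may depend on $c$.

Choose the unit vectors $e_\pm$ continuously along $\vartheta$. By \eqref{transport}, $e_\pm'=A_Ue_\pm-s_\pm e_\pm+O(f)$. For $\xi=pe_++qe_-$, the system $\xi'=A_V\xi$ becomes
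\begin{equation}\label{pq}
p'=s_+p+O(f)p+O(f)q,\qquad q'=s_-q+O(f)p+O(f)q,
\end{equation}
with $s_\pm=s_\pm(\vartheta(x))$.

Choose $x_0$ so that $\|f\|_{L^2(x_0,\infty)}$ is small. If $\|f\|$ is small, take $x_0=0$. By \eqref{gron} and Lemma \ref{lemhyp}, $\mp\int_x^{x+\ell}s_\pm\ge1$ for $x\ge x_0$. The quotient $\phi=q/p$ satisfies
\[
\phi'=(s_--s_+)\phi+f_0+f_1\phi+f_2\phi^2,\qquad |f_i|\lesssim f .
\]
Consider the integral equation
\[
\phi(x)=-\int_x^\infty\exp\Big(-\int_x^t(s_--s_+)\Big)\,(f_0+f_1\phi+f_2\phi^2)(t)\,dt .
\]
The exponential is $\lesssim e^{-(t-x)/\ell}$. So the right hand side is a contraction of the ball of radius $1/2$ in $L^\infty(x_0,\infty)$. Its fixed point satisfies
\[
|\phi(x)|\lesssim\int_x^\infty e^{-(t-x)/\ell}f(t)\,dt,
\]
whence $\|\phi\|_{L^2(x_0,\infty)}\lesssim\|f\|$.

By the first equation in \eqref{pq}, every solution with $|q|\le|p|/2$ on $[x_0,\infty)$ satisfies
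\[
|\xi(t)|\lesssim e^{-(t-x)/2\ell}|\xi(x)|,\qquad x_0\le x\le t .
\]
This proves $(ii)$. It also shows that $\phi$ defines the square integrable solution $\xi$, which proves $(i)$.

Finally, the same argument, run forward for $p/q$ with initial value $0$ at $x_0$, yields a solution $\widetilde\xi$ with $|p|\le|q|/2$ which grows at the same exponential rate. The angle between $\xi$ and $\widetilde\xi$ is bounded below. Hence the Green function on $[x_0,\infty)$ built from these two solutions is $O(e^{-|t-x|/2\ell})$, and $c\notin\sigma_{ess}(H_V)$. As $c\notin\sE$ was arbitrary, $V$ is admissible.
\end{proof}

\section{The corrector $\Psi_C$}\label{sec4}

The map $\Psi_L$ is not injective if $g\ge1$, since $\vartheta$ can be modified at the expense of $w$. The corrector removes this freedom. Its construction rests on the following interpolation property.

\begin{lemma}\label{lemI}
The map
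\[
\cI:\cT\to(\R\cup\{\infty\})^g,\qquad \theta\mapsto\big(M(\theta,c_j^+)\big)_{1\le j\le g},
\]
is a real analytic diffeomorphism.
\end{lemma}

\begin{proof}
Both manifolds are compact, connected and of dimension $g$. It therefore suffices to show that $\cI$ is an injective immersion. The poles of $M(\theta,\cdot)$ are simple, and they lie at $\infty$ and at the points of the divisor $\Delta_\theta:=\sum_j(\mu_j,y_j)$.

Suppose that $\cI(\theta)=\cI(\theta')$ with $\theta\ne\theta'$, and let $h:=M(\theta,\cdot)-M(\theta',\cdot)$. Then $h\not\equiv0$, and $h(\infty)=0$ by Lemma \ref{leme}$(iii)$. Hence
\[
\Delta:=(h)+\Delta_\theta+\Delta_{\theta'}
\]
is an effective divisor of degree $2g$ which contains $\infty$.

It also contains each $c_j^+$. If the common value of the two functions at $c_j^+$ is finite, then $h$ vanishes there. If it is infinite, then $c_j^+$ belongs to both $\Delta_\theta$ and $\Delta_{\theta'}$, while $h$ has at most a simple pole.

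Now $h$ is real on the circle $O_j$, so it changes sign an even number of times on $O_j$. The part of $(h)$ on $O_j$ thus has even degree, and so does the part of $\Delta$ on $O_j$. Being positive, the latter degree is at least $2$. Altogether $\deg\Delta\ge2g+1$, a contradiction.

Next suppose that $d\cI(\theta)[\widehat\theta]=0$ with $\widehat\theta\ne0$. Put $h:=\widehat\theta M(\theta,\cdot)$ and $\Delta:=(h)+2\Delta_\theta$. As in Lemma \ref{lememb}, $h\not\equiv0$. Again $\Delta$ is effective, has degree $2g$, and contains $\infty$. It contains $c_j^+$, because $h$ vanishes there if $M$ is finite, and $h/M^2$ vanishes there if $M$ is infinite. The same count gives a contradiction.
\end{proof}

\noindent
{\bf The vector field $Y$:}
The matrix $N$ induces on the projective line the real analytic vector field $\partial/\partial M$. Let $Y$ be the pullback by $\cI$ of $\sum_j\partial/\partial M_j$. For a local section $e$, set
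\begin{equation}\label{defgamma}
\gamma(\theta,p):=[e,Ye-Ne].
\end{equation}
If $e$ is multiplied by a function of $(\theta,p)$, then $\gamma$ is multiplied by its square. For $e=(1,M)^t$ one has $\gamma=YM-1$. The definition of $Y$ says that $\gamma(\theta,c_j^+)=0$ for all $j$.

\begin{lemma}\label{lemode}
Let $V\in L^2_{loc}$, let $\theta$ be a locally absolutely continuous path in $\cT$, and put $v:=V-U(\theta)$. Then
\begin{equation}\label{ode}
\theta'=X(\theta)+vY(\theta)\qquad\text{a.e.}
\end{equation}
if and only if, for each $j$, the line $M(\theta(x),c_j^+)$ is spanned by a solution of $\xi'=A_V\xi$ with $z=c_j$. In particular, the phase of an admissible potential satisfies \eqref{ode}.
\end{lemma}

\begin{proof}
Let $e=e(\theta(x),c_j^+)$. The condition on the $j$th line means that $[e,e'-A_Ve]=0$. By \eqref{transport} and $\gamma(\theta,c_j^+)=0$,
\[
[e,e'-A_Ve]=[e,(\theta'-X)e]-v[e,Ne]=[e,(\theta'-X-vY)e].
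\]
The right hand side vanishes for all $j$ exactly when $d\cI[\theta'-X-vY]=0$. The equivalence now follows from Lemma \ref{lemI}. The phase $\theta_V=\cI^{-1}((m_x(c_j))_j)$ is locally absolutely continuous and satisfies the condition on the lines.
\end{proof}

\noindent
{\bf Definition of $\Psi_C$:}
For $\theta_0\in\cT$ and $v\in L^2(\R_+)$, equation \eqref{ode} has a unique global solution with $\theta(0)=\theta_0$, since $\cT$ is compact. We set $\Psi_C(\theta_0,v):=(\theta,v)$. This pair belongs to $\cX$, and its defect satisfies
\begin{equation}\label{defect}
f\lesssim|v| .
\end{equation}

\section{Proof of Theorem \ref{main}}\label{sec5}

We first show that $\Psi=\Psi_L\circ\Psi_C$ defines coordinates on $\cC$, and then compute $Z$ in these coordinates.

\subsection{New coordinates}

\begin{proposition}\label{propcoord}
The map $\Psi$ satisfies {\rm (N1)}, {\rm (N2)} and {\rm (N4)}.
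\end{proposition}

\begin{proof}
Let $(\theta,v)=\Psi_C(\theta_0,v)$ and $V=U(\theta)+v$. By \eqref{defect} and Propositions \ref{propL} and \ref{propdich}, $V$ is admissible and $D(V)\lesssim\|v\|^2$. By Lemma \ref{lemode} and Proposition \ref{propdich}$(ii)$, the line $M(\theta(x),c_j^+)$ is spanned by the Weyl solution at $c_j$. Thus $\theta=\theta_V$, which is (N2). In particular, $V$ determines $\theta_0$ and $v$, so $\Psi$ is injective.

Conversely, let $V\in\cC$. Write $V=U(\vartheta)+w$ with $\|f\|^2\lesssim D(V)$. By Proposition \ref{propdich}$(i)$, applied at $c_1,\dots,c_g$, and by Lemma \ref{lemI}, the function $\dist(\theta_V,\vartheta)$ is in $L^2(\R_+)$. Its norm is $\lesssim\|f\|$ if $D(V)$ is small. Therefore
\[
v:=V-U(\theta_V)=w+U(\vartheta)-U(\theta_V)\in L^2(\R_+),
\]
with $\|v\|^2\lesssim D(V)$ if $D(V)$ is small. By Lemma \ref{lemode}, $V=\Psi(\theta_V(0),v)$.
\end{proof}

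\subsection{The functional $Z$ in the new coordinates}

In this subsection $V$ is any admissible potential, $\theta=\theta_V$, and $v=V-U(\theta)\in L^2_{loc}$. The shifted potential $V_x:=V(x+\cdot)$ is admissible and has phase $\theta(x+\cdot)$. We write $\nu_n(x)$ for the eigenvalues of $H^\sharp_{V_x}$ outside $\sE$, and
\[
\tau(x,\lambda):=\tau\big(m_x(\lambda),M_+(\theta(x),\lambda)\big).
\]
With $e_\pm=e(\theta(x),z^\pm)$ and $\gamma_-:=\gamma(\theta(x),z^-)$, define
\begin{equation}\label{defB}
B(x,z):=\frac{\gamma_-}{[e_-,e_+]}\,\frac{[\xi,e_+]}{[\xi,e_-]} .
\end{equation}
This expression does not depend on the normalizations of $\xi$ and $e_\pm$. For the sections $e=(1,M)^t$ it reads
\begin{equation}\label{B2}
B=\frac{\gamma_-\,(m_x-M_+)}{(M_++M_-)(m_x+M_-)}=\gamma_-\Big(\frac1{M_++M_-}-\frac1{m_x+M_-}\Big).
\end{equation}

\begin{lemma}\label{lemB}
The function $WB(x,\cdot)$ is meromorphic on $\C\setminus\sE$ and real on the real axis there. Its poles are simple and lie among the $\nu_n(x)$. Uniformly in $x$, it is bounded near each interior point of $\sE$ and satisfies
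\begin{align}
|WB|&\lesssim1+|z-\lambda_i|^{1/2}/|\im z|&&\text{for $z$ near $\lambda_i$},\label{edge}\\
|WB|&\lesssim|z|/|\im z|&&\text{for $|z|$ large}.\label{large}
\end{align}
\end{lemma}

\begin{proof}
The zeros of the Wronskian $[\xi,e_-]$ in $\C\setminus\sE$ are the eigenvalues $\nu_n(x)$. They are simple, since the $z$-derivative of the Wronskian is a nonzero multiple of the squared norm of the eigenfunction. At $z=c_j$ one has $[\xi,e_+]=0$ by \eqref{phase}, and hence $[\xi,e_-]\ne0$. So $B$ vanishes at the poles of $W$. This proves the statements on the poles.

By symmetry we may assume $\im z>0$. Then $|m_x+M_-|\ge\im M_-$. Near an interior point of $\sE$, the claimed bound follows from \eqref{B2} and Lemma \ref{leme}$(iii)$.

Let $\psi_-$ be the solution for $U_{\theta(x)}$ with initial data $e_-=(e_{-,1},e_{-,2})^t$. Then
\begin{equation}\label{green}
\im\big(e_{-,2}\,\overline{e_{-,1}}\big)=-\im z\int_{-\infty}^0|\psi_-|^2 .
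\end{equation}
For large $|z|$ take $e_-=(1,-M_-)^t$. Then $|\psi_-|\ge1/2$ on an interval of length $\asymp|z|^{-1/2}$, so $\im M_-\gtrsim|z|^{-1/2}\im z$. Since $|\gamma_-|\lesssim1$ and $|W|\asymp|M_++M_-|\asymp|z|^{1/2}$, formula \eqref{B2} gives \eqref{large}.

Near $\lambda_i$ use the sections of Lemma \ref{leme}$(ii)$. Finitely many of them cover $\cT$, and $W\gamma_-/[e_-,e_+]$ is bounded. The function $\eta\mapsto\im(\eta_2\overline{\eta_1})/|\eta|^2$ is Lipschitz on the projective line. It is nonnegative at $\xi$, and by \eqref{green} it is at most $-C^{-1}\im z$ at $e_-$. Hence $|[\xi,e_-]|\gtrsim|\xi|\im z$. Therefore
\[
\Big|\frac{[\xi,e_+]}{[\xi,e_-]}-1\Big|=\frac{|[\xi,e_+-e_-]|}{|[\xi,e_-]|}\lesssim\frac{|z-\lambda_i|^{1/2}}{\im z},
\]
which yields \eqref{edge}.
\end{proof}

The function $B$ governs the variation of both terms in \eqref{defZ}.

\begin{lemma}\label{lemvar}
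$(i)$ For a.e. $\lambda\in\sE$ and all $T>0$, the following identity holds in $[0,\infty]$:
\[
\log\tau(T,\lambda)=\log\tau(0,\lambda)+2\int_0^Tv(x)\re B(x,\lambda)\,dx .
\]

\noindent
$(ii)$ As long as it stays outside $\sE$, each eigenvalue $\nu(x)$ is locally absolutely continuous, with
\[
\nu'=-v\,\Res_{z=\nu}B .
\]
For $0\le x\le T$ the eigenvalues have a common lower bound.
\end{lemma}

\begin{proof}
By \eqref{transport} and \eqref{ode}, the vector $e_\pm'-A_Ve_\pm-v(Y-N)e_\pm$ is a multiple of $e_\pm$. Expand $(Y-N)e_\pm$ in the basis $e_+,e_-$. This gives
\[
e_\pm'=A_Ve_\pm+a_\pm e_\pm+v\,b_\pm e_\mp,\qquad b_-=\gamma_-/[e_-,e_+],
\]
with coefficients $a_\pm$ which are holomorphic in $z$ and locally integrable in $x$. Consequently
\begin{equation}\label{wr}
[\xi,e_-]'=a_-[\xi,e_-]+v\,b_-[\xi,e_+],\qquad [e_-,e_+]'=(a_-+a_+)[e_-,e_+].
\end{equation}

Let $\lambda$ be an interior point of $\sE$ at which $m$ has a finite boundary value, and use $e=(1,M)^t$. Then $e_+=\overline{e_-}$, $a_+=\overline{a_-}$, and
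\[
\tau=\frac{|[\xi,e_-]|^2}{|[\xi,\overline\xi]|\,|[e_-,e_+]|}.
\]
The Wronskian $[\xi,\overline\xi]$ does not depend on $x$. If it vanishes, then $\tau\equiv\infty$. Otherwise \eqref{wr} gives
\[
(\log\tau)'=2\re(a_-+vB)-2\re a_-=2v\re B .
\]
This proves $(i)$.

Near a real point $z\notin\sE$, the function $[\xi,e_-]$ is absolutely continuous in $x$ with values in the holomorphic functions of $z$, and its zeros are simple. By the implicit function theorem and \eqref{wr},
\[
\nu'=-\frac{v\,b_-[\xi,e_+]}{\partial_z[\xi,e_-]}\Big|_{z=\nu}=-v\,\Res_{z=\nu}B .
\]
Finally, for $\lambda<\inf\sigma(H_V)$ the value $m_x(\lambda)$ is finite and continuous in $x$, and it decreases to $-\infty$ as $\lambda\to-\infty$. By Dini's theorem, $m_x+M_-<0$ for all $x\in[0,T]$ once $\lambda$ is sufficiently negative. This gives the lower bound.
\end{proof}

\begin{proposition}[Step-by-step identity]\label{propstep}
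For every $T>0$ one has, in $[0,\infty]$,
\begin{equation}\label{step}
Z(V)=Z(V_T)+\frac18\int_0^Tv^2dx .
\end{equation}
\end{proposition}

\begin{proof}
Let $k_\Lambda(z):=\Lambda^2/(z^2+\Lambda^2)$, and let $\chi_\e$ be the cutoff of Appendix A. It vanishes near the $\lambda_i$ and near infinity, and it increases to $1$ elsewhere as $\e\downarrow0$. Define
\[
P_{\Lambda,\e}(\lambda):=\int_{\lambda_i}^\lambda\chi_\e k_\Lambda W\,dt,\qquad
Z_{\Lambda,\e}(x):=\frac1{2\pi}\int_\sE\chi_\e k_\Lambda\,\omega\log\tau(x,\cdot)\,d\lambda+\sum_nP_{\Lambda,\e}(\nu_n(x)),
\]
with $\lambda_i$ as in the definition of $P$.

For $x\in[0,T]$, only eigenvalues in a fixed compact subset of $\R\setminus\sE$ contribute to the sum, and they never meet the points $c_j$. So the sum is finite and absolutely continuous in $x$.

Put $h(x,z):=k_\Lambda(z)W(z)B(x,z)$. On $\sE$ one has $\im h=k_\Lambda\omega\re B$. By Lemma \ref{lemvar} and Fubini's theorem,
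\[
Z_{\Lambda,\e}(T)=Z_{\Lambda,\e}(0)+\int_0^Tv\,\Big(\frac1\pi\int_\sE\chi_\e\im h\,d\lambda-\sum_n\chi_\e(\nu_n)\Res_{\nu_n}h\Big)dx,
\]
where the last term is finite.

By Lemma \ref{lemB}, the function $h(x,\cdot)$ satisfies the assumptions of Lemma \ref{lemA}, uniformly in $x$. The expression in parentheses therefore equals
\[
2\re\Res_{\ii\Lambda}h+O_\Lambda(\e^{1/2})=-\re\big(zWB\big)\big|_{z=\ii\Lambda}+O_\Lambda(\e^{1/2}).
\]
It follows that
\[
Z_{\Lambda,\e}(0)=Z_{\Lambda,\e}(T)+\int_0^Tv\,\re\big(zWB\big)\big|_{z=\ii\Lambda}\,dx+O_{\Lambda,T,V}(\e^{1/2}).
\]
Let first $\e\downarrow0$ and then $\Lambda\uparrow\infty$. By monotone convergence, $Z_{\Lambda,\e}(x)$ tends to $Z(V_x)$. By Lemma \ref{lemHE}, the integral tends to $\frac18\int_0^Tv^2dx$.
\end{proof}

Since $Z(V_T)\ge0$, \eqref{step} gives $Z(V)\ge\frac18\int_0^\infty v^2dx$. The opposite inequality is obtained by approximation.

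\begin{proposition}\label{proplsc}
One has $Z(V)\le\frac18\int_0^\infty v^2dx$.
\end{proposition}

\begin{proof}
Let $V^T$ be equal to $V$ on $[0,T]$ and to $U_{\theta(T)}(\cdot-T)$ on $(T,\infty)$. This potential is admissible. By \eqref{phase}, its Weyl solutions at $c_1,\dots,c_g$ span the same lines as those of $V$ at $x=T$, and hence on all of $[0,T]$. So $V^T$ and $V$ have the same phase on $[0,T]$.

The potential $U_{\theta(T)}$ has phase $x\mapsto\theta(T)\cdot x$, and $Z(U_{\theta(T)})=0$ by (F2). Thus Proposition \ref{propstep} yields
\[
Z(V^T)=\frac18\int_0^Tv^2dx .
\]
It remains to show that $Z(V)\le\liminf_{T\to\infty}Z(V^T)$. Note that all these functionals involve the same point $\theta(0)$.

As $H_V$ is in the limit point case, the Weyl functions $m^T$ of $V^T$ converge to $m$ on the upper half plane. Set
\[
r^T:=\frac{m^T-M_+}{m^T+M_-},\qquad r:=\frac{m-M_+}{m+M_-},\qquad M_\pm=M_\pm(\theta(0),\cdot).
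\]
On $\sE$ one has $\log\tau(m,M_+)=-\log(1-|r|^2)$, and similarly for $m^T$.

Let $I$ be a compact interval in the interior of $\sE$. The functions $r^T$ are holomorphic and uniformly bounded on a rectangle in the upper half plane whose base is a neighbourhood of $I$, and they converge there to $r$. Hence their boundary values converge weakly in $L^2(I)$. The functional
\[
r\mapsto-\int_I\log(1-|r|^2)\,\omega\,d\lambda
\]
is convex, and it is lower semicontinuous by Fatou's lemma. It is therefore weakly lower semicontinuous. Exhausting $\sE$ by finite unions of such intervals, we get the required inequality for the integral in \eqref{defZ}.

The operators $H^\sharp_{V^T}$ converge to $H^\sharp_V$ in the strong resolvent sense, since the compactly supported functions in the domain of $H^\sharp_V$ form a core. So, for large $T$, disjoint neighbourhoods of finitely many $\nu_n$ each contain an eigenvalue of $H^\sharp_{V^T}$. As $P$ is nonnegative and continuous at the $\nu_n$, the inequality for the sum follows.
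\end{proof}

\subsection{Summary of the proof of Theorem \ref{main}}

Items (N1), (N2) and (N4) are Proposition \ref{propcoord}. Identity \eqref{sumrule} follows from Propositions \ref{propstep} and \ref{proplsc}. Together with (N2) it gives (N3). \hfill$\square$

\section{Proof of Theorem \ref{thmKS} and Corollary \ref{corKS}}\label{sec6}

If $d$ is the hyperbolic distance between $m$ and $n$, then $\tau(m,n)=\cosh^2(d/2)$. The function $\log\cosh$ is convex, and $\log\cosh2t\le4\log\cosh t$. Hence
\begin{equation}\label{tri}
\log\tau(m,n')\le2\log\tau(m,n)+2\log\tau(n,n').
\end{equation}
We also note that $\tau(n,n')=1+|n-n'|^2/(4\im n\,\im n')$.

\medskip
\noindent
{\em Proof of Theorem \ref{thmKS}.}
Let $V$ be admissible. By Lemma \ref{lemode} and Theorem \ref{main}, $V\in\cC$ if and only if $Z(V)<\infty$. We show that the finiteness of the two terms in \eqref{defZ} is equivalent to (S2) and (S3), respectively.

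Imposing a Dirichlet condition at $0$ changes the resolvent of $H_V^\sharp$ by an operator of rank one. The resulting operator is the direct sum of $H_V$ and of an operator on $\R_-$. The eigenvalues of the latter outside $\sE$ are poles of $M_-$, so there is at most one in each gap. Therefore, for any $t>0$, the numbers of $\nu_n$ and of $E_n$ at distance greater than $t$ from $\sE$ differ by at most $2(g+1)$. Both sequences are bounded below and accumulate at most at the $\lambda_i$, where $P\asymp\dist(\cdot,\sE)^{3/2}$. Hence $\sum P(\nu_n)<\infty$ if and only if (S2) holds.

The integrand in (S3) is $\omega\log\tau(m,\ii\omega)$. By \eqref{tri}, it suffices to check that
\[
\int_\sE\omega\log\tau(M_+,\ii\omega)\,d\lambda<\infty .
\]
Near $\lambda_i$, formula \eqref{defM} shows that the logarithm is $O(1+|\log|\lambda-\lambda_i||)$. For large $\lambda$ one has $M_+-\ii\omega=O(\lambda^{-1/2})$ and $\omega\asymp\lambda^{1/2}$, so the integrand is $O(\lambda^{-3/2})$. This proves the claim.

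If $V\in\cC$, then $V$ is admissible, and so (S2) and (S3) hold. By (S3), $\im m>0$ a.e. on $\sE$, which gives (S1). Conversely, in the limit point case (S1) and (S2) imply that $V$ is admissible. Then (S2) and (S3) give $Z(V)<\infty$, and $V\in\cC$. \hfill$\square$

\medskip
\noindent
{\em Proof of Corollary \ref{corKS}.}
We use the following classical consequence of the Gelfand--Levitan equation (see \cite{GL}, \cite{Le}). Let $\rho_1$ be the spectral measure of a potential $V_1\in L^2_{loc}$ with $H_{V_1}$ bounded below. Let $\rho_2$ be a positive Radon measure such that $\rho_2-\rho_1$ has compact support and $\supp\rho_2$ has a finite accumulation point. Then $\rho_2$ is the spectral measure of a potential $V_2$ with $V_2-V_1$ continuous. The operator $H_{V_2}$ is bounded below, and hence in the limit point case.

In either direction of the corollary we may therefore assume that $\rho$ and $\widetilde\rho$ are the spectral measures of potentials $V,\widetilde V\in L^2_{loc}$. By \eqref{atk}, their Weyl functions satisfy
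\[
m(z)-\widetilde m(z)=\int\frac{d(\rho-\widetilde\rho)(t)}{t-z}.
\]
On $[\lambda_*+1,\infty)$ this difference is real and $O(\lambda^{-1})$, while $\omega-\sqrt\lambda=O(\lambda^{-1/2})$. Real translations preserve $\tau$. So by \eqref{tri}, the integrals
\[
\int_{\lambda_*+1}^\infty\omega\log\tau(m,\ii\omega)\,d\lambda\qquad\text{and}\qquad
\int_{\lambda_*+1}^\infty\sqrt\lambda\,\log\tau(\widetilde m,\ii\sqrt\lambda)\,d\lambda
\]
converge or diverge together.

On bounded sets, $\log^+|m|$ is integrable, $|m+\ii\omega|\ge\omega$, and $\im m=\pi\rho'$. Hence the part of the integral in (S3) below $\lambda_*+1$ is finite if and only if (b) holds. For the same reason, (b) implies that the corresponding part for $\widetilde m$ is finite. Moreover, (a) is equivalent to (S1) together with (S2), and $\widetilde\rho$ has support $[0,\infty)$ when (a) holds. It remains to apply Theorem \ref{thmKS} to $V$ with the set $\sE$, and to $\widetilde V$ with the set $[0,\infty)$. \hfill$\square$

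\section{Appendix A: a version of the residue theorem}

Eigenvalues may accumulate at the band edges. We avoid these points by means of almost analytic cutoffs, as in the Helffer--Sj\"ostrand formula \cite{HS}. Fix a smooth even function $\chi$ which equals $1$ on $[-1,1]$, vanishes outside $[-2,2]$, and is nonincreasing on $\R_+$. Extend it to $\C$ by
\[
\widetilde\chi(a+\ii b):=\big(\chi(a)+\ii b\chi'(a)\big)\chi(b).
\]
Then $|\overline\partial\widetilde\chi|\lesssim|b|$, and $\overline\partial\widetilde\chi$ is supported in $1\le\max(|a|,|b|)\le2$. For small $\e>0$ set
\[
\chi_\e(z):=\widetilde\chi(\e z)-\sum_{i=0}^{2g}\widetilde\chi\big((z-\lambda_i)/\e\big).
\]
On the real axis, $0\le\chi_\e\le1$, and $\chi_\e$ increases to $1$ outside the $\lambda_i$ as $\e\downarrow0$.

\begin{lemma}\label{lemA}
Let $h$ be meromorphic on $\C\setminus\sE$ with $h(\overline z)=\overline{h(z)}$. Assume that its poles are simple and are either real or equal to $\pm\ii\Lambda$. Assume further that $h$ is bounded near each interior point of $\sE$, and that
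\[
|h|\le C\Big(1+\frac{|z-\lambda_i|^{1/2}}{|\im z|}\Big)\ \text{ near each }\lambda_i,\qquad
|h|\le\frac{C}{|z|\,|\im z|}\ \text{ for large }|z| .
\]
Then, for all sufficiently small $\e$,
\[
\Big|\frac1\pi\int_\sE\chi_\e\im h\,d\lambda-\sum_{\nu\in\R\setminus\sE}\chi_\e(\nu)\Res_\nu h-2\re\Res_{\ii\Lambda}h\Big|\lesssim C\e^{1/2}.
\]
The threshold for $\e$ depends only on $\Lambda$ and on the regions in which the two bounds hold.
\end{lemma}

\begin{proof}
Near the support of $\chi_\e$, the function $h$ is integrable and has finitely many poles. In the sense of distributions,
\[
\overline\partial h=\pi\sum_p(\Res_ph)\,\delta_p-\im h(\lambda+\ii0)\,d\lambda|_\sE .
\]
For small $\e$ one has $\chi_\e(\pm\ii\Lambda)=1$. So the expression to be estimated equals $\pi^{-1}\int_\C h\,\overline\partial\chi_\e$, the integral being taken with respect to area.

Near $\lambda_i$, the function $\overline\partial\chi_\e$ is $O(|\im z|/\e^2)$ and is supported in a disc of radius $O(\e)$. This region contributes $O(C\e^{1/2})$. In the region $|z|\asymp1/\e$ one has $\overline\partial\chi_\e=O(\e^2|\im z|)$, and the contribution is $O(C\e)$.
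\end{proof}

\section{Appendix B: the high energy limit of $B$}

\begin{lemma}\label{lemHE}
Let $V$ be admissible and $T>0$. For $z=\ii\Lambda$ and $\Lambda\to\infty$,
\[
zW(z)B(\cdot,z)\to v/8\qquad\text{in } L^2(0,T).
\]
\end{lemma}

\begin{proof}
Put $\kappa:=\sqrt{-z}$, so that $\re\kappa=|\kappa|/\sqrt2$. Write $M_\pm=M_\pm(\theta(x),z)$ and $u(x):=m_x(z)-M_+$, and use the sections $e=(1,M)^t$. By \eqref{atk} and Lemma \ref{leme}$(iii)$, uniformly on $[0,T+1]$,
\[
m_x=-\kappa+o(1),\qquad M_\pm=-\kappa+o(1),\qquad \gamma_\pm:=\gamma(\theta(x),z^\pm)=-1+o(1).
\]
The Riccati equation $m_x'=V-z-m_x^2$, together with (F1) and \eqref{ode}, gives
\[
u'=-v\gamma_+-(m_x+M_+)u .
\]
Integrating backward from $T+1$, we get for $0\le x\le T$
\[
u(x)=\int_x^{T+1}v(t)\gamma_+(t)\exp\Big(\int_x^t(m_s+M_+)\,ds\Big)dt+O(e^{-|\kappa|}).
\]
The exponential equals $e^{-2\kappa(t-x)}(1+o(1))$. The kernels $2\kappa e^{-2\kappa t}$, $t>0$, have integral $1$ and $L^1$ norm $\sqrt2$, and they concentrate at $0$. Since $v\in L^2(0,T+1)$, it follows that $2\kappa u\to-v$ in $L^2(0,T)$.

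Finally, $W=-\kappa(1+o(1))$, and \eqref{B2} gives $B=-u\,(1+o(1))/(4\kappa^2)$. Hence $zWB=-\frac14\kappa u\,(1+o(1))$, which tends to $v/8$.
\end{proof}

\end{document}
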